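\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Stationary laws on the half-line]{Stationary laws of the exclusion process and of the KPZ equation on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the extremal stationary laws of the asymmetric exclusion process on the half-line with a reservoir form a one-parameter family built from $q$-Meixner polynomials. We determine exactly which initial configurations are attracted to each of them. We also prove the classification of stationary laws of the half-line KPZ equation conjectured by Barraquand and Corwin.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Liggett \cite{L76} found all stationary laws of the asymmetric simple exclusion process (ASEP) on $\mathbb Z$. A year earlier, in \cite{L75}, he had studied the process on the half-line with a reservoir, where most stationary laws are not product measures. Under a relation between the boundary rates, he constructed a family of such laws and proved convergence to them from product initial laws with a limiting density. Explicit descriptions were given by Gro\ss kinsky \cite{G}, by Sasamoto and Williams \cite{SW}, and by Bryc and Weso{\l}owski \cite{BW17}. A multispecies version was recently studied in \cite{BT}. To our knowledge, it has remained open whether this family contains all extremal stationary laws.

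The same question arises for the KPZ equation. On the line it was settled in \cite{JRS,DS}. On the half-line, Barraquand and Corwin \cite{BC} proved stationarity of the laws predicted in \cite{BLD}, and conjectured that there are no other extremal ones. We understand that the analogous conjecture for geometric last passage percolation has recently been proved by Das, Sorensen and Yang.

Our main result, Theorem \ref{T2}, answers the question for ASEP, with no relation between the boundary rates. It follows from Theorem \ref{T1}, which replaces Liggett's convergence theorem by a necessary and sufficient condition on an arbitrary initial configuration. Theorem \ref{T3} gives the classification for the KPZ equation. For that equation we do not treat the domains of attraction.

We start from an idea of Bryc and Weso{\l}owski \cite{BW05}. If orthogonal martingale polynomials have a recurrence that is linear in time, then conditional moments at several times can be read off from just two matrices. These matrices satisfy the relations of \cite{DEHP}, and the value on which we condition is a free parameter. This gives a continuous family of stationary laws with computable currents and densities. The family is the known one from \cite{G,SW,BW17}; Section \ref{S2} derives the properties we need. The new step, in Section \ref{S3}, is to show that comparison with this family controls every initial configuration. Section \ref{S4} carries out a similar comparison for the KPZ equation, where the family is taken from \cite{BC} and the polynomials are not needed.

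\subsection{Assumptions}
Fix $0\le q<1$, $\alpha>0$ and $\gamma\ge0$. A configuration is a sequence $\eta=(\eta(k))_{k\ge1}$ of zeros and ones. Each bond $(k,k+1)$ has a Poisson clock of rate $1$, which moves a particle from $k$ to $k+1$ if this is possible, and a clock of rate $q$ for the opposite move. Two more clocks, of rates $\alpha$ and $\gamma$, set $\eta(1)$ to $1$ and to $0$, respectively. All copies of the process use the same clocks, and initial configurations are independent of the clocks. This coupling preserves the order $\eta\le\eta'$.

Let $N_t$ be the net number of particles that enter by time $t$. The instantaneous currents are
$$j_0=\alpha-(\alpha+\gamma)\eta(1),\qquad j_k=\eta(k)(1-\eta(k+1))-q\eta(k+1)(1-\eta(k)).$$
Let $b\le c$ be the roots of $\alpha z^2-(1-q-\alpha+\gamma)z-\gamma$. Then
\begin{equation}\label{bc}
-1<b\le0\le c,\qquad \gamma=-\alpha bc,\qquad \alpha(1+b)(1+c)=1-q.
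\end{equation}
Put
$$\rho_*=\max\Big\{\frac12,\frac c{1+c}\Big\},\qquad J(\rho)=(1-q)\rho(1-\rho),\qquad v(\rho)=-J'(\rho).$$
We say that $\eta$ has \emph{type} $\rho\in[\rho_*,1]$ if
$$\lim_{n\to\infty}\max\Big\{\rho_*,\frac{\eta(1)+\dots+\eta(n)}n\Big\}=\rho.$$
Thus type $\rho>\rho_*$ means density $\rho$, and type $\rho_*$ means upper density at most $\rho_*$.

\section{$q$-Meixner polynomials and stationary laws}\label{S2}
Write $(z)_n=\prod_{k=0}^{n-1}(1-zq^k)$. Define $p_n=p_n(x,t)$ by $p_{-1}=0$, $p_0=1$ and
$$xp_n=p_{n+1}+(b+c)q^np_n+(1-q^n)(t-bcq^{n-1})p_{n-1}.$$
These are the Al-Salam--Chihara polynomials $Q_n(x|b+c,(1-q)bc,(1-q)t)$ of \cite{BW05} with $\theta=\tau=0$, except that the initial time may now be negative. The recurrence is equivalent to
\begin{equation}\label{gf}
\sum_{n\ge0}\frac{p_n(x,t)}{(q)_n}z^n=\prod_{k\ge0}\frac{(1-bzq^k)(1-czq^k)}{1-xzq^k+tz^2q^{2k}}.
\end{equation}
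For $t>0$ let $\phi_n(x,t)=p_n(x,t)/\prod_{k=1}^n(1-q^k)(t-bcq^{k-1})$. The column $\phi=(\phi_n)_{n\ge0}$ satisfies $x\phi=(\mathbf e+t\mathbf d)\phi$, where, with $\phi_{-1}=0$,
$$(\mathbf d\phi)_n=(1-q^{n+1})\phi_{n+1},\qquad
(\mathbf e\phi)_n=\phi_{n-1}+(b+c)q^n\phi_n-bcq^n(\mathbf d\phi)_n.$$
A direct calculation gives $\mathbf{de}-q\mathbf{ed}=(1-q)\mathbf 1$. Put $M_0=\mathbf 1+\mathbf e$ and $M_1=\mathbf 1+\mathbf d$. By \eqref{bc}, these tridiagonal matrices have non-negative entries, and for every column $w$,
\begin{equation}\label{alg}
\begin{gathered}
M_1M_0-qM_0M_1=(1-q)(M_0+M_1),\\
((\alpha M_0-\gamma M_1)w)_0=(1-q)w_0.
\end{gathered}
\end{equation}

The following formula motivates our definition. If $p_n(X_t,t)$ are the orthogonal martingales of a Markov process, as in \cite{BW05}, then $\phi_n(X_t,t)$ are reverse martingales. Hence for $t_1\le\dots\le t_n\le1$,
$$E\Big(\prod_{k=1}^n(1+t_k+X_{t_k})\Big|X_1=x\Big)=\big((M_0+t_1M_1)\cdots(M_0+t_nM_1)\phi(x,1)\big)_0.$$
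We use only the right hand side, which is a polynomial in $x$. Its coefficients in $t_1,\dots,t_n$ will be the weights of configurations. For $\rho\in[\rho_*,1)$ set
$$A=\frac\rho{1-\rho}\ge\max\{1,c\},\qquad x=A+A^{-1},\qquad \phi_n=\phi_n(x,1).$$
Note that $1/(2+x)=\rho(1-\rho)$.

\begin{lemma}\label{L1}
All $\phi_n$ are positive. If $\rho>\rho_*$, then $\phi_{n+1}/\phi_n\to A$. If $\rho=\rho_*>1/2$, then $\mathbf d\phi=\phi/c$.
\end{lemma}
\begin{proof}
At $t=1$ the product in \eqref{gf} factors as $\frac{(cz)_\infty}{(Az)_\infty}\cdot\frac{(bz)_\infty}{(z/A)_\infty}$. By the $q$-binomial theorem,
$$\phi_n=\frac{A^n}{(bc)_n}\sum_{j=0}^n\frac{(c/A)_{n-j}}{(q)_{n-j}}\,\frac{(bA)_j}{(q)_j}\,A^{-2j}.$$
All terms are non-negative and the last one is positive. If $A>\max\{1,c\}$, the sum has a finite positive limit by dominated convergence. If $A=c$, only the last term remains, and $\phi_n=c^{-n}/(q)_n$.
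\end{proof}

For a word $w=w_1\dots w_n$ of zeros and ones, define
\begin{equation}\label{mu}
\mu_\rho(w)=(2+x)^{-n}(M_{w_1}\cdots M_{w_n}\phi)_0.
\end{equation}
Since $(M_0+M_1)\phi=(2+x)\phi$, there is a law $\mu_\rho$ under which \eqref{mu} is the probability that $\eta$ begins with $w$. The numerator has degree at most $n$ in $x$, so $\mu_\rho(w)$ is a polynomial in $\rho(1-\rho)$. Therefore $\mu_\rho$ is weakly continuous in $\rho$, and we define $\mu_1$ by continuity.

\begin{proposition}\label{P1}
For every $\rho\in[\rho_*,1]$ the law $\mu_\rho$ is stationary, and it has the following properties.
\begin{enumerate}
\item[(a)] $Ej_0=J(\rho)$, and $N_t/t\to J(\rho)$ in $L_1$.
\item[(b)] If $\rho>\rho_*$, then $\eta$ has density $\rho$ a.s. If $\rho=1$, it has finitely many holes.
\item[(c)] If $\rho=\rho_*>1/2$, then $\eta$ has density $1-\rho_*$ a.s.
\end{enumerate}
\end{proposition}
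\begin{proof}
Write $\mu=\mu_\rho$ and $J=J(\rho)$. By \eqref{alg}, for all words $w,w'$,
\begin{equation}\label{rel}
\begin{gathered}
\mu(w10w')-q\mu(w01w')=J\big(\mu(w0w')+\mu(w1w')\big),\\
\alpha\mu(0w)-\gamma\mu(1w)=J\mu(w).
\end{gathered}
\end{equation}
Fix $w$ of length $n$. Let $a_k=(2w_k-1)J\mu(w^{(k)})$, where $w^{(k)}$ is $w$ with the $k$-th letter deleted. By \eqref{rel}, the net flow of probability into the cylinder $w$ is $a_1$ from the reservoir, $a_{k+1}-a_k$ from the bond $(k,k+1)$ for $k<n$, and $-a_n$ from the bond $(n,n+1)$. The sum is zero, so $\mu$ is stationary.

From \eqref{rel} we also get $Ej_0=J$ and the constant regression
$$E(j_k|\eta(1),\dots,\eta(k-1))=J.$$
Thus $j_1,j_3,j_5,\dots$ are uncorrelated. The net flux through $(k,k+1)$ up to time $t$ differs from $N_t$ by at most $k$. It differs from $\int_0^tj_k(\eta_s)ds$ by a martingale of variance at most $t$. Averaging over $k=1,3,\dots,2n-1$ gives
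$$E|N_t/t-J|\le 2n/t+t^{-1/2}+n^{-1/2},$$
which proves (a).

Let $\rho_*<\rho<1$. Consider the Markov chain on $\{0,1,\dots\}$, started at $0$, which goes from $n$ to $m$ and prints the letter $i$ with probability $M_i(n,m)\phi_m/((2+x)\phi_n)$. The printed sequence has law $\mu$. This is an irreducible birth and death chain. By Lemma \ref{L1}, the ratio of its upward and downward probabilities tends to $A^2>1$, so it is transient. Hence the conditional probability of printing $1$ tends a.s.\ to $(1+A)/(2+x)=\rho$. The law of large numbers for bounded martingale differences gives density $\rho$.

For $\rho=1$ we have $J=0$. Moving the holes of $w$ to site $1$ one at a time, we see from \eqref{rel} that
$$\mu(w)=\mu(1\dots1)\prod_{k:\,w_k=0}\gamma q^{k-1}/\alpha.$$
This is a product measure with finitely many holes. In case (c), Lemma \ref{L1} shows that $\phi$ is an eigenvector of $M_0$ and $M_1$, so $\mu$ is Bernoulli with density $1/(1+c)=1-\rho_*$.
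\end{proof}

\section{Currents and domains of attraction}\label{S3}
A \emph{height} of $\eta$ is a function $h$ on $\{0,1,\dots\}$ with $h(k)-h(k-1)=\eta(k)$. The two clocks of the bond $(k,k+1)$ replace $h(k)$ by $\max\{h(k-1),h(k+1)-1\}$ and by $\min\{h(k-1)+1,h(k+1)\}$. The reservoir clocks replace $h(0)$ by $h(1)-1$ and by $h(1)$. So the evolution $h\mapsto h_t$ preserves the pointwise order and commutes with adding constants. Put
$$F_t(h)=h_t(0)=h(0)-N_t.$$

To \emph{cut $h$ at $m$} means to form the heights
$$h^-(k)=h(\min\{k,m\}),\qquad h^+(k)=h(\max\{k,m\})-\max\{m-k,0\}.$$
Their configurations are $\eta^-$, which is $\eta$ with all sites after $m$ emptied, and $\eta^+$, which is $\eta$ with the sites $1,\dots,m$ filled. We have $h=\max\{h^-,h^+\}$ and $\eta^-\le\eta\le\eta^+$.

The next lemma says that the first of these relations nearly persists. The device of comparing labels with a reversible measure comes from \cite{BS}; see also \cite{ACH}.

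\begin{lemma}\label{cut}
For all $h,m,t$ there is a random variable $I$, with $EI$ bounded by a constant that depends only on $q$, such that
$$\big(h_t(k)-h^-_t(k)\big)\big(h_t(k)-h_t^+(k)\big)\le I\qquad\text{for all }k\ge0.$$
Both factors are non-negative integers. The first is non-decreasing in $k$, and the second is non-increasing.
\end{lemma}
\begin{proof}
Call a site a discrepancy if $\eta^-_t=0$ and $\eta^+_t=1$ there, and mark it with the value of $\eta_t$. Discrepancies are never created, and they disappear only at site $1$. Label them from left to right, keeping the labels in order. A discrepancy that has disappeared retains its label and its last mark. The marks form a word, which at time $0$ consists of finitely many zeros followed by ones. Let $I$ be the number of its inversions at time $t$, that is, of pairs in which a one precedes a zero.

The first factor counts the ones that have disappeared or lie in $[1,k]$. The second counts the zeros that lie to the right of $k$. This gives all the assertions except the bound on $EI$.

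The word changes only when a clock rings between two adjacent discrepancies, and such rings do not affect $(\eta^-,\eta^+)$. Thus, given the path of $(\eta^-,\eta^+)$, the word is a Markov chain in which each pair of consecutive labels, during prescribed time intervals, makes the moves $10\to01$ at rate $1$ and $01\to10$ at rate $q$. Give weight $q^j$ to a word with $j$ inversions. These weights satisfy detailed balance for each pair and dominate the initial law. Hence they dominate the law at time $t$. The number of words with $j$ inversions is at most the number $p(j)$ of partitions of $j$, so $EI\le\sum_jjp(j)q^j<\infty$.
\end{proof}

For $y\ge0$ define
$$g(y)=\max_{\rho_*\le\rho\le1}\big(\rho y+J(\rho)\big),\qquad \Phi_t(h)=\max_{k\ge0}\big(h(k)-tg(k/t)\big).$$
The maximizing $\rho$ is unique and equals $g'(y)$. It is $\rho_*$ for $y\le v(\rho_*)$, it is $1$ for $y\ge v(1)=1-q$, and it solves $v(\rho)=y$ in between. In particular $g(y)=y$ for $y\ge1-q$, so the maximum in $\Phi_t$ is attained at some $k\le M:=\lceil(1-q)t\rceil$. Also,
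\begin{equation}\label{range}
-tJ(\rho_*)\le\Phi_t(h)-h(0)\le0.
\end{equation}

We need a Hopf--Lax formula at the boundary. Such formulas belong to hydrodynamics, see \cite{Sep,Bah}. We derive the version we need from Proposition \ref{P1}.

\begin{proposition}\label{HL}
As $t\to\infty$, we have $\sup_hE|F_t(h)-\Phi_t(h)|=o(t)$.
\end{proposition}
\begin{proof}
Since $|N_t|$ is at most the number of rings of the reservoir clocks, by \eqref{range} it suffices to prove convergence in probability. In this proof, $o(t)$ is understood in probability, uniformly in $h$. By $H$ we denote the height of a sample of $\mu_\rho$, with $H(0)=0$.

Let $W_m(k)=\min\{k-m,0\}$ and $G_t(m)=-F_t(W_m)$. Monotonicity gives $0\le G_t(m+1)-G_t(m)\le1$. Since $h\ge h(m)+W_m$,
\begin{equation}\label{low}
F_t(h)\ge h(m)-G_t(m).
\end{equation}
Apply this to $H$ with $\rho>\rho_*$. By Proposition \ref{P1}, $G_t(\lfloor yt\rfloor)\ge t(\rho y+J(\rho))-o(t)$. Optimizing over $\rho$ and using the Lipschitz property, we get
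\begin{equation}\label{G}
G_t(m)\ge tg(m/t)-o(t)\qquad\text{uniformly in }m\le M.
\end{equation}

Next fix $\eps>0$. Choose $0=m_0<\dots<m_L=M$ with gaps at most $\eps t$ and with $L$ bounded in $t$. Cut $h$ at $m_1$, cut the resulting $h^+$ at $m_2$, and so on. The $i$-th piece is at most $h(m_{i-1})+\eps t+W_{m_{i-1}}$. The remaining piece is at most $k\mapsto h(M)-M+k$. By comparison with $\mu_1$, its value of $F_t$ is at most $h(M)-M+o(t)$. By Lemma \ref{cut}, each cut satisfies $F_t(h)\le\max\{F_t(h^-),F_t(h^+)\}+I$. Since $\eps$ is arbitrary,
\begin{equation}\label{up}
F_t(h)\le\max\Big\{\max_{m\le M}\big(h(m)-G_t(m)\big),\ h(M)-M\Big\}+o(t).
\end{equation}
Together with \eqref{G}, this gives $F_t(h)\le\Phi_t(h)+o(t)$.

By \eqref{low} and the Lipschitz property, it remains to show that
\begin{equation}\label{G2}
G_t(\lfloor yt\rfloor)\le tg(y)+o(t),\qquad 0\le y\le1-q.
\end{equation}
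Apply \eqref{up} to $H$ with $\rho_*<\rho<1$. The left hand side is $-tJ(\rho)+o(t)$. The function $\rho y-g(y)$ attains its maximum $-J(\rho)$ only at $y=v(\rho)<1-q$. So by \eqref{G}, with probability tending to one, the maximum in \eqref{up} is attained at some $m$ within $\eps t$ of $v(\rho)t$. For this $m$ we have $G_t(m)\le\rho m+tJ(\rho)+o(t)$. This proves \eqref{G2} for $y=v(\rho)$, and by continuity for $v(\rho_*)\le y\le1-q$.

If $\rho_*=1/2$, we are done. Otherwise we repeat the argument with $\mu_{\rho_*}$, which has density $1-\rho_*$. The function $(1-\rho_*)y-g(y)$ attains its maximum $-J(\rho_*)$ only at $0$, so \eqref{G2} holds for $y=0$. Finally, let $0<y<v(\rho_*)$, $m=\lfloor yt\rfloor$ and $s=yt/v(\rho_*)$. At time $s$ the height started from $W_m$ is at least $-G_s(m)+W_0$. Hence $G_t(m)$ is at most $G_s(m)$ plus a copy of $G_{t-s}(0)$. This sum is at most $\rho_*m+tJ(\rho_*)+o(t)$, as required.
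\end{proof}

From now on, the heights of given initial configurations are normalized by $h(0)=0$.

\begin{lemma}\label{order}
If $\eta$ and $\eta'$ have types $\rho<\rho'$, then $P(\eta_t(k)>\eta'_t(k))\to0$ for every $k$.
\end{lemma}
\begin{proof}
Choose $r\in(\rho,\rho')$ and put $y=v(r)$. Cut both heights $h,h'$ at $m=\lfloor yt\rfloor$. Since $r$ is the only maximizer in the definition of $g(y)$,
\begin{equation}\label{strict}
\rho y-g(y)<-J(\rho),\qquad \rho'y-g(y)<-J(\rho').
\end{equation}

Taking the term with index $\lfloor v(\rho')t\rfloor$ gives $\Phi_t(h')\ge-tJ(\rho')-o(t)$. As $g$ increases, the maximum in $\Phi_t(h'^-)$ is attained in $[0,m]$. Since $g'\le r$ on $[0,y]$, it is at most $t(\rho'y-g(y))+o(t)$. By \eqref{strict} and Proposition \ref{HL}, $h'_t(0)-h'^-_t(0)\to\infty$ in probability. When this difference exceeds $I$, Lemma \ref{cut} forces $h'_t=h'^+_t$. Hence $P(\eta'_t=\eta'^+_t)\to1$.

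Similarly $\Phi_t(h)\ge-tJ(\rho)-o(t)$, where for $\rho=\rho_*$ we take the term with index $0$. As $g'\le1$, the maximum in $\Phi_t(h^+)$ is attained in $[m,M]$. Since $g'\ge r$ on $[y,\infty)$, it is at most $t(\rho y-g(y))+o(t)$. Thus $h_t(0)-h^+_t(0)\to\infty$ in probability, and the same holds at site $k$. By Lemma \ref{cut}, $P(\eta_t(k)=\eta_t^-(k))\to1$.

Finally, $\eta^-$ is empty after $m$ and $\eta'^+$ is full up to $m$. So $\eta^-_t\le\eta'^+_t$ for all $t$.
\end{proof}

Applied to stationary processes, the lemma shows that $\mu_\rho$ increases stochastically on $(\rho_*,1]$, and by continuity on $[\rho_*,1]$. In particular, the upper density under $\mu_{\rho_*}$ is at most $\rho_*$. Therefore
\begin{equation}\label{type}
\mu_\rho\text{-almost every configuration has type }\rho,\qquad\rho_*\le\rho\le1.
\end{equation}

\begin{lemma}\label{ends}
The process started from the empty configuration converges in law to $\mu_{\rho_*}$. The process started from the full configuration converges in law to $\mu_1$.
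\end{lemma}
\begin{proof}
Let $\eta_0$ be empty and let $\zeta_0$ have law $\mu_{\rho_*}$. Then $\eta_t\le\zeta_t$, and the law of $\eta_t$ increases with $t$. So $d_k(t)=P(\eta_t(k)\ne\zeta_t(k))$ is non-increasing. By Proposition \ref{HL},
$$(\alpha+\gamma)\int_0^td_1(s)\,ds=EN_t-tJ(\rho_*)=o(t),$$
and hence $d_1(t)\to0$.

Let $k\ge2$, and consider the clocks that affect the sites $1,\dots,k$. With a fixed positive probability, their only rings during $[t,t+1]$ are that of the clock of rate $\alpha$, followed by those of the rate one clocks of $(1,2),\dots,(k-1,k)$, in this order. These rings move the value at site $k$ to site $k-1$. Thus $d_k(t)\le C_kd_{k-1}(t+1)$, and $d_k(t)\to0$ by induction.

For the full configuration the inequalities between the processes are reversed, $\Phi_t=0=-tJ(1)$, and the same proof applies.
\end{proof}

\begin{theorem}\label{T1}
Let the process start from a fixed configuration $\eta$, and let $\rho\in[\rho_*,1]$. The following are equivalent.
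\begin{enumerate}
\item[(i)] $\eta$ has type $\rho$.
\item[(ii)] If $\zeta_0$ has law $\mu_\rho$, then $P(\eta_t(k)\ne\zeta_t(k))\to0$ for every $k$.
\item[(iii)] The law of $\eta_t$ converges to $\mu_\rho$.
\item[(iv)] $EN_t/t\to J(\rho)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (i), first with $\rho_*<\rho<1$. Take $\rho_*<r<\rho<r'<1$. By Lemma \ref{order} and \eqref{type}, with probability tending to one, both $\eta_t(k)$ and $\zeta_t(k)$ lie between the values of the stationary processes with laws $\mu_r$ and $\mu_{r'}$. Hence
$$\limsup_{t\to\infty}P(\eta_t(k)\ne\zeta_t(k))\le\mu_{r'}(\eta(k)=1)-\mu_r(\eta(k)=1).$$
Letting $r,r'\to\rho$ gives (ii). If $\rho=\rho_*$, we replace the lower process by the one started empty. If $\rho=1$, we replace the upper process by the one started full. In both cases Lemma \ref{ends} completes the argument.

Clearly (ii) implies (iii). Since $EN_t=\int_0^tEj_0(\eta_s)ds$, (iii) implies (iv).

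Assume (iv). By Proposition \ref{HL}, $\Phi_t(h)=-tJ(\rho)+o(t)$. If $\rho<r<1$, then with $t=n/v(r)$ we get
$$h(n)\le\Phi_t(h)+tg(v(r))=rn+t(J(r)-J(\rho))+o(n)\le rn+o(n).$$
So $\limsup h(n)/n\le\rho$, which is trivially true also for $\rho=1$. This proves (i) if $\rho=\rho_*$.

Let $\rho>\rho_*$, and let $k_t\le M$ attain the maximum in $\Phi_t(h)$. Then
$$-tJ(\rho)+o(t)=h(k_t)-tg(k_t/t)\le\rho k_t-tg(k_t/t)+o(t)\le-tJ(\rho)+o(t).$$
Thus $h(k_t)=\rho k_t+o(t)$. Moreover $k_t/t\to v(\rho)>0$, because this is the only maximizer of $\rho y-g(y)$ on $[0,1-q]$. Taking $t=n/v(\rho)$, we have $k_t=n+o(n)$, and so $h(n)=\rho n+o(n)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{T2}
Let $0\le q<1$, $\alpha>0$ and $\gamma\ge0$. A law $\mu$ is stationary for ASEP on the half-line if and only if
$$\mu=\int_{[\rho_*,1]}\mu_\rho\,\pi(d\rho)$$
for a probability measure $\pi$. The measure $\pi$ is unique, and the extremal stationary laws are exactly the laws $\mu_\rho$.
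\end{theorem}
\begin{proof}
Let $\mu$ be stationary. By the ergodic theorem, the bounded averages $t^{-1}\int_0^tj_0(\eta_s)ds$ converge a.s. Hence $E(N_t|\eta_0=\eta)/t$ converges for $\mu$-almost every $\eta$. By Proposition \ref{HL} and \eqref{range}, the limit lies in $[0,J(\rho_*)]$. So it equals $J(\rho(\eta))$ for a unique $\rho(\eta)\in[\rho_*,1]$. By Theorem \ref{T1}, the process started from $\eta$ converges in law to $\mu_{\rho(\eta)}$. Stationarity now gives $\mu=\int\mu_{\rho(\eta)}\,\mu(d\eta)$.

Conversely, every mixture is stationary by Proposition \ref{P1}. By \eqref{type}, $\pi$ is the distribution of the type under $\mu$, so it is unique.
\end{proof}

\section{Some related processes}\label{S4}
\subsection{Several species}
An ordered $n$-tuple of configurations driven by the same clocks is a multispecies ASEP, whose reservoir inserts holes and particles of the strongest species. Extend the clocks to negative times.

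\begin{proposition}
For each $\rho\in[\rho_*,1]$ there is a function $\zeta^\rho$ of the clocks with the following property. If the process starts at time $-t$ from any fixed configuration of type $\rho$, then its state at time $0$ converges in probability to $\zeta^\rho$. The stationary laws of $n$ coupled copies are exactly the mixtures of the laws of $(\zeta^{\rho_1},\dots,\zeta^{\rho_n})$.
\end{proposition}
\begin{proof}
Take a two-sided stationary process with law $\mu_\rho$, and let $\zeta^\rho$ be its state at time $0$. Theorem \ref{T1}(ii) gives the convergence, which shows that $\zeta^\rho$ is a function of the clocks. The law of $(\zeta^{\rho_1},\dots,\zeta^{\rho_n})$ is a long time limit for a Feller process, so it is stationary. Under any stationary law of $n$ copies, each copy has a type a.s., by Theorem \ref{T2}. Starting from this law at time $-t$ and letting $t\to\infty$ gives the mixture.
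\end{proof}

\subsection{The KPZ equation}
Fix $u\in\mathbb R$ and a space-time white noise $\xi$. The solution of the half-line KPZ equation is $\log Z$, where $Z$ is the mild It\^o solution of
$$\partial_tZ=\tfrac12\partial_x^2Z+\xi Z\quad(x>0),\qquad\partial_xZ(t,0)=(u-\tfrac12)Z(t,0).$$
Let $K_{t,s}(x,y)$ be the Green function, defined by its Wiener chaos series, so that $Z_t=K_{t,s}Z_s$. Let $\mathcal C$ be the set of positive continuous functions on $[0,\infty)$ with $f(0)=1$. We call a law $\mu$ on $\mathcal C$ \emph{stationary} if $K_{1,0}f/K_{1,0}f(0)$ is a.s.\ a well defined element of $\mathcal C$ with law $\mu$, when $f$ has law $\mu$ and is independent of $\xi$. Thus we ask for invariance only at time one, and we impose no growth condition.

Put $\theta_*=\max\{0,-u\}$. For $\theta\ge\theta_*$ let $\nu_\theta$ be the law of
\begin{equation}\label{HY}
f(x)=e^{B_2(x)-\theta x}\Big(1+\Gamma\int_0^xe^{Y(s)}ds\Big),\qquad Y(s)=B_1(s)-B_2(s)+2\theta s.
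\end{equation}
Here $B_1,B_2$ are standard Brownian motions, $\Gamma$ is a gamma variable with shape $u+\theta$ and scale one, and the three are independent. If $u+\theta=0$, then $\Gamma=0$. Barraquand and Corwin \cite{BC} prove that $\nu_\theta$ is invariant at all times; their parameter $v$ is $-\theta$.

The family $\nu_\theta$ is weakly continuous. Since $\sup_x(|B_i(x)|-\delta x)$ is integrable for $\delta>0$, formula \eqref{HY} gives
\begin{equation}\label{slope}
E\sup_x\big(|\log f(x)-\theta x|-\delta x\big)<\infty,\qquad\theta>\theta_*.
\end{equation}
Under $\nu_{\theta_*}$ we have instead $x^{-1}\log f(x)\to-\theta_*$.

We first record standard properties of the kernel; compare \cite{AJRS} for the line.

\begin{lemma}\label{ker}
For integers $m<n$, the kernel $K=K_{n,m}$ has the same law as its transpose. It has a version with the following properties a.s.
\begin{enumerate}
\item[(a)] $K$ is continuous and positive, $K(x,y)\le C(1+x)^2e^{-(x-y)^2/C}$ with a finite random $C$, and $K_{n,l}K_{l,m}=K_{n,m}$.
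\item[(b)] If $K'$ is the kernel for a parameter $u'\le u$ and the same noise, then
$$K'(x,y)K(x',y')\ge K'(x',y)K(x,y')\qquad\text{for }x\le x',\ y\le y'.$$
\end{enumerate}
\end{lemma}
\begin{proof}
The Robin heat kernel is symmetric, so time reversal of $\xi$ gives the first claim. On bounded time intervals, this heat kernel and its space derivative are bounded by $Ct^{-1/2}e^{-(x-y)^2/Ct}$ and $Ct^{-1}e^{-(x-y)^2/Ct}$. Insert these bounds in the chaos series and use hypercontractivity. For each $r$ we get $\|K(x,y)\|_r\le Ce^{-(x-y)^2/C}$, and the same bound with an extra factor $\delta^{1/4}$ for increments of size $\delta\le1$ in either variable. Kolmogorov's criterion on unit squares, followed by summation over the squares, gives continuity and the bound in (a). The composition rule holds for fixed $x,y$ by the chaos series, and then everywhere by continuity.

For (b), first mollify $\xi$ in space. The kernel is then an integral over reflected Brownian paths. The weight of a path is the exponential of an additive functional of the noise, times $e^{-(u-1/2)L}$, where $L$ is the local time at zero. The two paths on the right hand side of (b) must meet. Exchange their parts before the first meeting. As in the Karlin--McGregor argument, this is a measure preserving injection into the pairs counted on the left, and it preserves the product of the noise weights. Before the meeting only the lower path collects local time, and this is now charged at $u'$ instead of $u$. So the weight does not decrease. The mollified kernels converge in $L_2$, which proves (b).

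By the half-line form of Mueller's positivity theorem \cite{CS,Par}, a.s.\ $K(x,0)>0$ for all $x$. By symmetry, $K(0,y)>0$ for all $y$. Now (b) with $u'=u$ gives $K(0,0)K(x,y)\ge K(x,0)K(0,y)>0$.
\end{proof}

A stationary law gives a \emph{stationary solution}. This is a sequence $(f_n)_{n\in\mathbb Z}$ in $\mathcal C$, jointly stationary with $\xi$, such that $f_n$ is proportional to $K_{n,n-1}f_{n-1}$ and the noise after time $n$ is independent of the past. We realize different stationary solutions on the same noise, conditionally independently.

\begin{lemma}\label{growth}
For $\theta\ge\theta_*$, the variable $\log K_{1,0}f_0(0)$ is integrable under $\nu_\theta$. There is a constant $\lambda_0$ such that for $\theta>\theta_*$, almost surely,
$$\lim\frac1n\log K_{n,0}f_0(0)=\lim\frac1n\log K_{0,-n}f_{-n}(0)=\lambda(\theta):=\lambda_0+\frac{\theta^2}2.$$
\end{lemma}
\begin{proof}
Let $\psi\ge0$ be a non-zero smooth function with compact support in $(0,\infty)$, and let $Z_t=K_{t,0}f_0$. By It\^o's formula, $\log\int Z_t\psi$ has drift $\beta_\psi(Z_t)$, where
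$$\beta_\psi(f)=\frac{\int f\psi''}{2\int f\psi}-\frac{\int f^2\psi^2}{2(\int f\psi)^2}.$$
The oscillation of $\log f$ on a bounded interval has all exponential moments. So all terms in It\^o's formula are integrable and the stochastic integral has mean zero. By stationarity, $\log K_{1,0}f_0(0)$ is integrable with mean $E\beta_\psi(f_0)$, whatever $\psi$ is.

Let $\theta>\theta_*$, and translate $\psi$ by $a\to\infty$. The function $f(a+\cdot)/f(a)$ again has the form \eqref{HY}, with new Brownian motions and with $\Gamma$ replaced by the variable $\Gamma_a$, independent of them, given by
$$1/\Gamma_a=e^{-Y(a)}/\Gamma+\int_0^ae^{Y(s)-Y(a)}ds.$$
Keeping only the integral over $[a-1,a]$ shows that each moment of $\Gamma_a$ is bounded for $a\ge1$. By Dufresne's identity, $\Gamma_a$ converges in law to a gamma variable with shape $2\theta$. For this shape, the logarithm of \eqref{HY} is a standard Brownian motion $B$ plus the drift $\theta x$; see \cite{MY} for both facts. So our mean equals $E\beta_\psi(e^{B(x)+\theta x})$ for every $\psi$. Take $\psi=e^{-\theta x}\chi$, with $\chi$ fixed and symmetric about some point. Then
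$$\beta_\psi(e^{B(x)+\theta x})=\frac{\theta^2}2-\theta\,\frac{\int e^B\chi'}{\int e^B\chi}+\beta_\chi(e^B).$$
The middle term has mean zero by reflection, so the mean is $\lambda(\theta)$.

By the ergodic theorem, both limits in the lemma exist and equal one variable $\Lambda$ with mean $\lambda(\theta)$. This variable is determined by the past, and also by $f_0$ and the future noise. Hence it is a function of $f_0$. Let $f_0'$ be independent of $f_0$, with law $\nu_{\theta'}$, $\theta'>\theta$. By \eqref{slope}, $f_0/f_0'$ is bounded, so $\Lambda(f_0)\le\Lambda'(f_0')$. Averaging over $f_0'$ and letting $\theta'\downarrow\theta$ gives $\Lambda\le\lambda(\theta)$. Therefore $\Lambda=\lambda(\theta)$.
\end{proof}

The proof below compares solutions through their semi-infinite polymers, as is done on the line in \cite{JRS}. The boundary supplies a zero-one law, which removes the need for any estimate on the unknown stationary law.

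\begin{theorem}\label{T3}
For every $u\in\mathbb R$, the stationary laws of the half-line KPZ equation are exactly the mixtures of the laws $\nu_\theta$, $\theta\ge\theta_*$. Each $\nu_\theta$ is extremal.
\end{theorem}
\begin{proof}
The laws $\nu_\theta$ are distinguished by the slope of $\log f$ at infinity. By ergodic decomposition, it suffices to show that each extremal stationary law $\mu$ is one of them.

\emph{Step 1: polymers have a velocity.} Given the noise and a stationary solution, let $Q_{m,x}$ be the law of the following Markov chain $(X_n)_{n\le m}$. It starts at $X_m=x$, and $X_{n-1}$ has conditional density proportional to $K_{n,n-1}(X_n,y)f_{n-1}(y)$. Put
$$V=\limsup_{n\to\infty}X_{-n}/n\in[0,\infty].$$
Fix a rational $a$ and let $\pi_m(x)=Q_{m,x}(V>a)$. By Lemma \ref{ker}(b) with $u'=u$, the chain is stochastically monotone, so $\pi_m$ is non-decreasing. Since $\pi_{m+1}(0)$ is an average of $\pi_m$ with a positive density, $\pi_{m+1}(0)\ge\pi_m(0)$. By stationarity this is an equality. Hence $\pi_m(x)$ depends on neither $m$ nor $x$, and by L\'evy's zero-one law it is $0$ or $1$.

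Thus $V$ is constant under $Q_{0,0}$. This constant is invariant under time shifts, so it is non-random when the stationary law is extremal.

\emph{Step 2: velocities order solutions.} The ratio
$$R_n(x,y)=K_{0,-n}(x,y)/K_{0,-n}(0,y)$$
is non-decreasing in $y$. The variable $R_n(x,X_{-n})/f_0(x)$ is the density of $Q_{0,x}$ with respect to $Q_{0,0}$ on $\sigma(X_k:k\le-n)$. So under $Q_{0,0}$, $R_n(x,X_{-n})$ is a reverse martingale, and it converges a.s.\ to a limit with mean $f_0(x)$. In particular,
\begin{equation}\label{min}
f_0(x)\ge R_n(x,0).
\end{equation}
Suppose that two stationary solutions have velocities $V<V'$. Independent samples of their chains satisfy $X_{-n}<X'_{-n}$ infinitely often. Hence the limits of the reverse martingales are ordered, and $f_0\le f_0'$.

\emph{Step 3: $\nu_\theta$ has velocity $\theta$ for $\theta>\theta_*$.} Take small $\eps\in\mathbb R$ and $\delta>0$. Let $(f'_n)$ be the stationary solution with parameter $\theta+\eps+\delta$. By \eqref{slope} and the Borel--Cantelli lemma, $e^{\eps y}f_{-n}(y)\le e^{o(n)}f'_{-n}(y)$ for all $y$, almost surely. So by Lemma \ref{growth},
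$$\int e^{\eps X_{-n}}dQ_{0,0}\le\exp\big(n\lambda(\theta+\eps+\delta)-n\lambda(\theta)+o(n)\big).$$
Chebyshev's inequality, used with both signs of $\eps$, and the Borel--Cantelli lemma give $X_{-n}/n\to\lambda'(\theta)=\theta$.

\emph{Step 4: comparison.} Let $V$ be the velocity of $\mu$. In the pointwise stochastic order, Steps 2 and 3 give $\nu_\theta\le\mu$ for $\theta_*<\theta<V$, and $\mu\le\nu_\theta$ for $\theta>\max\{V,\theta_*\}$. Under $\nu_\theta$, $f(1)\to\infty$ in probability as $\theta\to\infty$, so $V$ is finite. If $V>\theta_*$, continuity gives $\mu=\nu_V$.

Otherwise $\mu\le\nu_{\theta_*}$. Take $f\le f^*$ with these two laws, independent of $\xi$. By the ergodic theorem, $n^{-1}\log K_{n,0}f(0)$ tends to the constant $\ell=E\log K_{1,0}f(0)\in[-\infty,\infty)$. Likewise, $n^{-1}\log K_{n,0}f^*(0)$ tends to a variable $\Lambda^*$ with mean $E\log K_{1,0}f^*(0)$. We will show that
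\begin{equation}\label{last}
\Lambda^*\le\ell.
\end{equation}
Taking expectations then gives $K_{1,0}f(0)=K_{1,0}f^*(0)$ a.s. Since the kernel is positive, $f=f^*$, and $\mu=\nu_{\theta_*}$.

\emph{Step 5: proof of \eqref{last} for $u<0$.} Here $f^*(x)=e^{B(x)+ux}$. Let $T_n(y)=K_{n,0}(0,y)/K_{n,0}(0,0)$. By Lemma \ref{ker}, $T_n\ge T_1$, and $T_n$ has the law of $R_n(\cdot,0)$. By \eqref{min}, this law is dominated by $\nu_{\theta_*}$. So $\int T_nf^*$ is stochastically dominated by the integral of the product of two independent copies of $f^*$, which is finite. Thus the ratios
$$\frac{K_{n,0}f^*(0)}{K_{n,0}f(0)}\le\frac{\int T_nf^*}{\int T_1f}$$
are tight. This gives \eqref{last}, and proves the theorem for $u<0$.

\emph{Step 6: proof of \eqref{last} for $u\ge0$.} Fix $u'<0$, and let $R'_n$ be the ratio for this parameter. By Lemma \ref{ker}, $R_n'(x,0)$ increases with $n$. By \eqref{min}, it is bounded by a function distributed as $e^{B(x)+u'x}$. By monotone convergence, its limit $f'$ and the time shifts of $f'$ satisfy the recursion of a stationary solution for $u'$. They are continuous by Lemma \ref{ker}(a). By the case already proved, the only stationary law for $u'$ under which $f'$ tends to zero is that of $e^{B(x)+u'x}$.

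By \eqref{min} and Lemma \ref{ker}(b), the stationary solution with law $\mu$ satisfies
$$f_0(x)\ge R_n(x,0)\ge R'_n(x,0)\to f'(x).$$
Letting $u'\uparrow0$, we get $\liminf x^{-1}\log f(x)\ge0$ under $\mu$.

Now $\theta_*=0$. For $\theta>0$, let $f^\theta$ and $f^{3\theta}$ have laws $\nu_\theta$ and $\nu_{3\theta}$ and be independent of $\xi$. Comparing slopes, we find $(f^\theta)^2\le Cff^{3\theta}$ and $f^*\le Cf^\theta$, with a finite random $C$. The Cauchy--Schwarz inequality and Lemma \ref{growth} give
$$2\lambda(\theta)\le\ell+\lambda(3\theta),\qquad\Lambda^*\le\lambda(\theta).$$
Letting $\theta\downarrow0$, we obtain $\Lambda^*\le\lambda_0\le\ell$.
\end{proof}

\end{document}
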